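\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathbf 1}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Hel}{\operatorname{Hel}}

\begin{document}

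\title[Convergence to equilibrium for Duarte and nearest-neighbour KCM]{Convergence to equilibrium at all temperatures for Duarte and nearest-neighbour kinetically constrained models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kinetically constrained models (KCM) are Glauber dynamics with degenerate rates and a product equilibrium measure, used to describe the glass transition. Their time scales in the stationary regime are well understood. For critical KCM, however, relaxation after a sudden change of temperature has been established only when the final temperature is very high. We prove that the Duarte KCM converges to equilibrium, at least at stretched exponential speed, whatever the initial and final densities of empty sites. The same holds for every nearest-neighbour KCM on $\Z^2$ which is ergodic at all temperatures. The proof goes through a condition on bootstrap percolation inside closed sets, which makes sense for any update family in any dimension. Under this condition we show that the law of the KCM converges from every initial state, and we determine all the stationary measures, confirming in this setting a conjecture of Martinelli, Shapira and Toninelli. The mechanism is that free energy cannot be transported over long distances, even through regions which are partly frozen.
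\end{abstract}
\maketitle

\section{Introduction}

A kinetically constrained model (KCM) on $\Z^d$ is specified by a parameter $q\in(0,1)$ and by an \emph{update family} $\cU$, a finite collection of finite non-empty subsets of $\Z^d\setminus\{0\}$. Sites are either empty (infected) or occupied (healthy). A site $x$ is resampled at rate one, becoming empty with probability $q$, as long as $x+X$ is entirely empty for some $X\in\cU$. The product measure $\mu$ with density $q$ of empty sites is reversible, and small $q$ corresponds to low temperature. We refer to \cite{CMRT,HT} for the mathematical theory and for the role of these models in the physics of glasses.

Much is known about the process started from $\mu$. For the Duarte KCM, in which two of the North, South and West neighbours must be empty, Mar\^ech\'e, Martinelli and Toninelli \cite{MMT} determined that the relaxation time is $e^{\Theta((\log q)^4/q^2)}$ as $q\downarrow0$. Their work was a step towards the classification of all critical two-dimensional families, completed in \cite{Har}. A glass, however, is produced by a \emph{quench}: the system is prepared at a density $q_0$ and then evolves with another parameter $q$. The initial law is then singular with respect to $\mu$, and a finite relaxation time does not tell us that equilibrium is ever reached. The process is not attractive, it has no logarithmic Sobolev inequality, and it has many frozen stationary measures to which it could converge instead.

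Convergence to $\mu$ is nevertheless expected whenever both parameters are in the ergodic regime (see \cite[Section 3]{HfT}, \cite[Section 5]{HMT} and \cite[Chapter 7]{HT}). It was proved for all $q$ for the East model \cite{CMST,CFM,M1}, using its orientation. For $q$ large enough it was proved for the one-spin facilitated Fredrickson--Andersen model \cite{BCMRT} and for supercritical families \cite{M2}. For critical families, such as the Duarte one, the best result is due to Hartarsky and F.~Toninelli \cite{HfT}. They obtain exponential convergence for every update family, provided that $q$ exceeds a threshold close to $1$ which depends on $q_0$. Chleboun \cite{Chl} recently treated the related question of the mixing time in the whole open ergodic regime, for families contained in an open half-space; no such family is critical.

Our first main result (Theorem \ref{thm:quench}) removes all restrictions on the temperatures. For the Duarte KCM and all $q\in(0,1)$, $q_0\in(0,1]$, we prove that the law $\nu_t$ at time $t$ satisfies
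\[
|\nu_t(f)-\mu(f)|\le C\|f\|_\infty\, e^{-t^c}\qquad\text{for every $f$ depending on }[-t,t]^2 .
\]
The theorem covers every nearest-neighbour update family on $\Z^2$ which is not subcritical, whether rooted or unrooted, oriented or not. Subcritical families have permanently healthy sites when $q_0$ is small \cite{BBPS}, so this identifies exactly the nearest-neighbour planar KCM which equilibrate after every quench.

Our second main result (Theorem \ref{thm:general}) concerns arbitrary dimension and range. We call $\cU$ \emph{brittle} at density $\delta$ if, whenever infections are sprinkled with density $\delta$ in a set which is closed under bootstrap percolation, the part of the set which is not infected locally falls into small pieces. If $\cU$ is brittle at density $q^2$, we show that the law of the KCM converges from \emph{every} initial condition. Moreover, each closed set carries exactly one stationary measure, and all stationary measures are mixtures of these. The last statement is Conjecture 3 of Martinelli, Shapira and Toninelli \cite{MST}, whose results apply in one dimension, to translation invariant measures, or to the East model. The families of Theorem \ref{thm:quench} are brittle at all densities, and any family is brittle at high density.

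Let us describe the mechanism. The initial configuration contains rare patches which happen to look like $\mu$. If such patches survived forever, they would supply at all times the sparse infections that a large droplet needs in order to grow. We prove their survival in two steps. First, we measure relative entropy against a reference weight adapted to the frozen structure near the boundary of a box. The entropy flux across that boundary is then controlled by the nearby dissipation, so that the surroundings cannot pump free energy into the patch. This protects a patch of size $r$ for a time $e^{r^c}$. Second, we show that the small error in this estimate accumulates only while the system is visibly out of equilibrium on a larger scale, which again lasts for a short time. Iterating over the scales removes the limit on the time.

Entropy balances in boxes go back to Holley and Stroock \cite{HS}; our truncation of logarithms resembles that of \cite[Section 2]{MST}. Exchanging two independent copies is the disagreement percolation argument of van den Berg \cite{vdB}. The last step, from abundance of infection to convergence, follows the strategy of \cite{BCMRT}. We do not obtain the expected exponential rate, we do not track the dependence of the constants on $q$, and we leave open the low temperature quench for families of longer range.

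\section{Models and notation}

\subsection{Notation}
Let $\Omega=\{0,1\}^{\Z^d}$. We identify $\omega\in\Omega$ with its infected set $Y=\{x:\omega_x=0\}$, and an event is \emph{increasing} if it is preserved by enlarging $Y$. The configuration flipped at $x$ is $\omega^x$. A \emph{$\delta$-random} subset of $A$ contains each site of $A$ independently with probability $\delta$. The parameter $q\in(0,1)$ is fixed, and $\mu$ is the law of a $q$-random subset of $\Z^d$, or any of its marginals. A \emph{box} is a product of finite intervals. We set $B_r(x)=\{y:\|y-x\|_\infty\le r\}$ and $B_r=B_r(0)$.

The positive constants $c,C$ may depend on $d,\cU,q$ and on the parameter $\beta$ of Section \ref{sec:duarte}, and may change at each occurrence. The symbol $\e_r$ stands for a quantity bounded by $Ce^{-r^c}$. When it occurs in a hypothesis, the constants in the conclusion depend on those in the hypothesis. Thus $r^C\e_r$, $\sqrt{\e_r}$ and $\e_{r^c}$ are all of the form $\e_r$. Length scales are integers, tacitly assumed to exceed a large constant.

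\subsection{Models}
Let $c_x$ be the indicator that $x+X\subset Y$ for some $X\in\cU$; a flip at $x$ is \emph{legal} if $c_x=1$. The KCM has semigroup $P_t$ and generator
\[
\cL=\sum_x\cL_x,\qquad \cL_xf(\omega)=k_x(\omega)\big(f(\omega^x)-f(\omega)\big),
\]
where $k_x=qc_x$ if $\omega_x=1$ and $k_x=(1-q)c_x$ otherwise. For a box $B$ we write $\cL^B$ and $P^B_t$ when only the sites of $B$ are updated and the others count as healthy. Two sites $x,y$ are \emph{adjacent} if $y-x$ or $x-y$ belongs to a rule $X\in\cU$. Connectedness refers to this relation, and $r_\cU$ is the largest $\ell^\infty$ distance between adjacent sites.

We use the graphical construction by Poisson clocks and coins \cite{Lig}. A discrepancy between two copies can only move to an adjacent site when its clock rings. A union bound over paths therefore gives an integer $\kappa\ge3$ with the following property (\emph{finite speed of propagation}). Two processes which coincide initially in $B_{(\kappa-1)r}$, and follow the KCM rule there, agree in $B_r$ up to time $r$ except with probability $\e_r$. In particular, if $u:\Omega\to[0,1]$ depends on $B_r$, $t\le r$ and $B=B_{\kappa r}$, then
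\begin{equation}\label{eq:speed}
\cL^Bu=\cL u,\qquad \|P_tu-P_t^Bu\|_\infty\le\e_r,\qquad \|(\cL-\cL^B)P^B_tu\|_\infty\le\e_r .
\end{equation}

\subsection{Ergodic components}
For $A\subset\Z^d$ let $[Y]_A$ be the bootstrap percolation closure of $Y$ inside $A$. This is the smallest set which contains $Y\cap A$, and which contains $x\in A$ as soon as it contains $x+X$ for some $X\in\cU$. We write $[Y]=[Y]_{\Z^d}$. A set $Z$ is \emph{closed in $A$} if $[Z]_A=Z$, \emph{closed} if $[Z]=Z$, and \emph{admissible} if it is closed in some box. For admissible $Z$ let
\[
\Omega_Z=\{Y\subset Z:[Y]_Z=Z\},
\]
and let $\pi_Z$ be the law of a $q$-random subset of $Z$ conditioned on $\Omega_Z$.

The flips of $\cL^B$ preserve $[Y]_B$ and can infect all of it. Hence the irreducible classes of $\cL^B$ are the sets $\Omega_Z$ with $Z$ closed in $B$. We denote by $E_B$ the conditional expectation under $\mu$ given $\omega_{B^c}$ and $[Y]_B$. It resamples the configuration in $B$ according to $\pi_{[Y]_B}$.

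A \emph{fort} of an arbitrary set $Z$ is a finite non-empty $S\subset Z$ such that $x+X\not\subset Z\setminus S$ for all $x\in S$ and $X\in\cU$. This property depends only on the part of $Z$ within distance $r_\cU$ of $S$, and it passes to the connected components of $S$. We shall often use the following facts.
\begin{enumerate}[(F1)]
\item If $[W]_A\subset Z$, a fort of $Z$ which avoids $W$ also avoids $[W]_A$. Indeed, none of its sites can be the first to become infected.
\item A subset of $Z$ is in $\Omega_Z$ iff it meets every connected fort of $Z$. This follows from (F1), and from the fact that $Z\setminus[Y]_Z$ is either empty or a fort.
\item Condition a $q$-random set on the states of some sites and on an increasing event. On the remaining sites it still dominates a $q$-random set, by the Harris inequality. In particular $\pi_Z$ dominates a $q$-random subset of $Z$.
\end{enumerate}

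\section{Brittle KCM}

Let $W\subset Z$, $x\in Z$, and fix a scale $\ell$. Put $\overline W=[W]_{Z\cap B_\ell(x)}$. The \emph{cell} of $x$ is $\{x\}$ if $x\in\overline W$, and otherwise it is the connected component of $x$ in $Z\setminus\overline W$. We say that $W$ \emph{isolates} $x$ if this cell is contained in $B_{\ell/2}(x)$. This property is increasing in $W$, and it depends only on $W$ and $Z$ inside $B_\ell(x)$.

\begin{definition}[Brittle families]
The family $\cU$ is \emph{brittle at density $\delta$} if, uniformly over admissible $Z$ and $x\in Z$, a $\delta$-random subset of $Z$ fails to isolate $x$ with probability at most $\e_\ell$.
\end{definition}

\begin{theorem}\label{thm:general}
Let $d\ge1$ and let $\cU$ be brittle at density $q^2$.
\begin{enumerate}[(a)]
\item For every closed $Z\subset\Z^d$ the weak limit $\pi_Z=\lim_n\pi_{Z\cap B_n}$ exists. It is reversible, and $\pi_Z([Y]=Z)=1$.
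\item Every stationary measure $\nu$ satisfies $\nu=\int\pi_{[Y]}\,\nu(dY)$.
\item For every initial law $\nu$, the law $\nu P_t$ converges weakly to a stationary measure as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $N$ be the number of sites adjacent to the origin. A site which is not isolated starts a self-avoiding path of at least $\ell/(2r_\cU)$ sites of $Z\setminus W$. So the theorem applies to every update family when $q^2>1-1/N$. It applies for all $q$ to the families of Section \ref{sec:duarte}.
\end{remark}

In the rest of this section $\cU$ is brittle at density $q^2$. The theorem rests on two propositions. Let $T(r)<\infty$ be the smallest constant such that
\[
\var_{\pi_Z}(g)\le T(r)\sum_{x\in Z}\pi_Z(c_x\var_xg)
\]
for all admissible $Z\subset B_r$ and all $g$, where $\var_x$ is the $\mu$-variance in the variable $\omega_x$.

\begin{proposition}[Relaxation in an ergodic component]\label{prop:gap}
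$T(r)\le C\sqrt r$.
\end{proposition}

If $B$ is a box inside a cube of radius $r$, and $0\le a\le1$ satisfies $E_Ba\le\eta$, then
\begin{align}
\mu\big((g-E_Bg)^2\big)&\le T(r)\sum_{x\in B}\mu(c_x\var_xg),\label{eq:poincare}\\
\mu(ag^2)&\le2\mu\big((g-E_Bg)^2\big)+2\eta\,\mu(g^2).\label{eq:rare}
\end{align}
The second bound follows from $g^2\le2(g-E_Bg)^2+2(E_Bg)^2$. Both are obtained class by class.

For a probability measure $\nu$ and a finite set $V\supset B_{r_\cU}(x)$, let $f_V$ be the $\mu$-density of the marginal of $\nu$ on $V$. The \emph{dissipation} at $x$ is
\begin{equation}\label{eq:diss}
\cD_x^V(\nu)=\mu\big(c_x\var_x\sqrt{f_V}\big)=\frac12\sum_{\omega\in\{0,1\}^V}\Big(\sqrt{\nu(\omega)k_x(\omega)}-\sqrt{\nu(\omega^x)k_x(\omega^x)}\Big)^2 .
\end{equation}
It is at most $1$. It is non-decreasing in $V$, because $(a,b)\mapsto(\sqrt a-\sqrt b)^2$ is subadditive.

\begin{proposition}[Total dissipation]\label{prop:diss}
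Let $(\nu_t)_{t\ge0}$ be probability measures on $\{0,1\}^{B_{3r}}$ such that
\begin{equation}\label{eq:forward}
\tfrac{d}{dt}\nu_t(\varphi)=\nu_t(\cL\varphi)\qquad\text{for every $\varphi$ depending on }B_{2r},
\end{equation}
with $t\mapsto\nu_t$ continuous. Then, for all $t\ge0$,
\[
\int_0^t\sum_{x\in B_r}\cD_x^{B_{r+r_\cU}}(\nu_{t'})\,dt'\le
\begin{cases}r^C+\e_rt&\text{in general},\\ \e_r(1+t)&\text{if }\nu_0=\mu.\end{cases}
\]
\end{proposition}

Nothing is assumed about the dynamics outside $B_{2r}$. In particular it may react to the state of the interior.

\subsection{Preliminary tools: exchanging two copies}

\begin{lemma}[Local infection]\label{lem:local}
If $Y\subset Z$ isolates $x$ and $x\notin[Y]_{Z\cap B_\ell(x)}$, then the cell of $x$ is a fort of $Z$ which avoids $Y$. Consequently, for admissible $Z$ and $x\in Z$,
\[
\pi_Z\big(x\notin[Y]_{Z\cap B_\ell(x)}\big)\le\e_\ell .
\]
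\end{lemma}
\begin{proof}
Every site of $Z$ which is adjacent to the cell $K$ and is not in $K$ belongs to $[Y]_{Z\cap B_\ell(x)}$. So a site $y\in K$ with $y+X\subset Z\setminus K$ would belong to this closure, which is absurd. The bound follows from (F2), (F3) and brittleness.
\end{proof}

\begin{lemma}[Exchange]\label{lem:exchange}
Let $D,Z,Z'$ be finite sets, with $Z$ and $Z'$ equal on $D^+=\bigcup_{x\in D}B_\ell(x)$. Let $Y$ be a $q$-random subset of $Z$, conditioned on prescribed states at some sites and on meeting all members of a family of connected forts of $Z$. Let $Y'$ be an independent set of the same kind for $Z'$. Assume that the prescriptions coincide on $D^+$, and that both families include all connected forts contained in one of the cubes $B_{\ell/2}(x)$, $x\in D$. Then the total variation distance between the laws of $Y\cap D$ and $Y'\cap D$ is at most
\[
\bbP\big(Y\cap Y'\text{ fails to isolate some site of }D\cap Z\big).
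\]
\end{lemma}
\begin{proof}
Suppose that $W=Y\cap Y'$ isolates all sites of $D\cap Z$, and exchange $Y$ and $Y'$ on the union of their cells. This preserves $W$, hence the cells. It also preserves the prescribed states and the product of the two Bernoulli weights.

Forts which meet $W$, or which avoid the cells, are still met after the exchange. Any other connected fort lies inside one cell, by (F1). It therefore belongs to both families, so it was met by both sets and still is. Thus the exchange is a measure preserving involution of the isolation event, and it swaps $Y\cap D$ with $Y'\cap D$.
\end{proof}

\subsection{A recursion on the scale and proof of Proposition \ref{prop:gap}}
Let $Z\subset B_r$ be closed in a box $\Lambda$, let $\pi=\pi_Z$, and take $g$ with $\pi(g)=0$ and $\pi(g^2)=1$. Set
\[
\ell=\lfloor r^{1/(4d+4)}\rfloor,\qquad E_x=E_{\Lambda\cap B_{6\ell}(x)},\qquad z(Y)=\bigcup_y[Y]_{Z\cap B_\ell(y)} .
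\]
The set $\Omega_Z$ is a union of classes of $E_x$, so \eqref{eq:poincare} and \eqref{eq:rare} hold with $\pi$ in place of $\mu$ and the sum restricted to $Z$. Whether a site belongs to $z(Y)$ depends only on $Y$ within distance $2\ell$. Let $G=\{Y\in\Omega_Z:z(Y)=Z\}$ and $\tilde g=g\id_G$. Then
\begin{equation}\label{eq:split}
1\le2\pi(g^2\id_{G^c})+2\var_\pi(\tilde g).
\end{equation}

For $x\in Z$, let $a_x$ be the indicator that $x\notin z(Y)$ while $x+X\subset z(Y)$ for some $X\in\cU$. If $Y\in\Omega_Z\setminus G$ then $z(Y)$ is not closed in $Z$, so $\id_{G^c}\le\sum_xa_x$. If $a_x=1$, then $x$ belongs to the admissible set $Z'=[Y]_{\Lambda\cap B_{6\ell}(x)}$ but not to $[Y]_{Z'\cap B_\ell(x)}$. Lemma \ref{lem:local} gives $E_xa_x\le\e_\ell$.

To bound the variance, let $Y,Y'$ be independent with law $\pi$, and let $W=Y\cap Y'$. Partition $Z$ into the components of $Z\setminus[W]_Z$ and the single sites of $[W]_Z$. As in Lemma \ref{lem:exchange}, exchanging $Y$ and $Y'$ on any parts preserves $W$ and the probability of the pair. For a function $\varphi$ of a uniform $\sigma\in\{\pm1\}^n$, the Poincar\'e inequality of the hypercube gives
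\[
\bbE\big(\varphi(\sigma)-\varphi(-\sigma)\big)^2\le4\var(\varphi)\le\sum_i\bbE\big(\varphi(\sigma)-\varphi(\sigma^i)\big)^2 .
\]
Apply this with one sign for each part, indicating whether the part is exchanged. We obtain
\[
2\var_\pi(\tilde g)\le\sum_{x\in Z}\bbE\big(\tilde g(Y)-\tilde g(Y^{(x)})\big)^2,
\]
where $Y^{(x)}$ equals $Y'$ on the part containing $x$ and $Y$ elsewhere. The pairs $(Y^{(x)},W)$ and $(Y,W)$ have the same law.

Let $\cI_x$ be the event that $W$ isolates every site of $Z\cap B_{3\ell}(x)$. On this event $Y$ and $Y^{(x)}$ differ only in $B_{\ell/2}(x)$, because the part containing $x$ lies in its cell. By Lemma \ref{lem:local} and (F2), both sets infect each $y\in Z\cap B_{3\ell}(x)$ inside $Z\cap B_\ell(y)$. Hence they lie in the same class of $E_x$, and either both or neither are in $G$. It follows that
\[
\bbE\big(\tilde g(Y)-\tilde g(Y^{(x)})\big)^2\le4\pi\big((g-E_xg)^2\big)+4\pi(b_xg^2),\qquad b_x(Y)=\id_G(Y)\,\bbP(\cI_x^c\mid Y).
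\]
If a class of $E_x$ meets $G$, its closure contains $Z\cap B_{4\ell}(x)$, which is the set on which $\cI_x$ depends. By (F3), conditionally on such a class for $Y$, the set $W$ dominates a $q^2$-random set there. Therefore $E_xb_x\le\e_\ell$.

Inserting these bounds in \eqref{eq:split}, and using \eqref{eq:rare} and then \eqref{eq:poincare}, we get
\[
1\le C\ell^d\,T(6\ell)\sum_{x\in Z}\pi(c_x\var_xg)+\e_r .
\]
So $T(r)\le C\ell^dT(6\ell)$ for large $r$. Since $\ell^{d+1}\le r^{1/4}$, the proposition follows by induction.\qed

\subsection{The entropy flux and proof of Proposition \ref{prop:diss}}
The measures $(1-\eta)\nu_t+\eta\mu$ also satisfy \eqref{eq:forward}, so by continuity we may assume that all configurations have positive probability. Let $\ell=\lfloor r^{c_1}\rfloor$, with $c_1>0$ a small constant to be chosen. Fix $s$ with $r\le s\le2r-20\ell$ and put
\[
V=B_s,\qquad U=B_{s+2\ell},\qquad A=U\setminus B_{s-2\ell},\qquad V'=B_{s+20\ell}.
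\]
Besides the configuration in $V$, we observe which sites of $U$ can be infected locally:
\[
z=z(\omega)=\bigcup_y[Y]_{B_\ell(y)},\qquad \xi(\omega)=(\omega_V,\ z\cap U).
\]
A flip at $x$ changes $z$ only in $B_{2\ell}(x)$, so $\xi$ depends on $B_{s+4\ell}$. Note that $Y\subset z$ and, by (F1), that $Y$ meets every fort of $z$.

\begin{definition}[The reference weight]
For $\sigma\in\{0,1\}^V$ and $\zeta\subset U$, call a fort of $\zeta$ \emph{small} if it is connected, has $\ell^\infty$-diameter at most $\ell$, and lies in $B_{s+\ell}$. Let
\begin{gather*}
\cE(\sigma,\zeta)=\{\omega:\ \omega_V=\sigma,\ Y\cap U\subset\zeta,\ Y\text{ meets every small fort of }\zeta\},\\
\rho(\sigma,\zeta)=e^{-\ell|A\setminus\zeta|}\,\mu\big(\cE(\sigma,\zeta)\big).
\end{gather*}
\end{definition}

We have $\omega\in\cE(\xi(\omega))$, so $\rho(\xi(\omega))\ge e^{-r^C}$. Let $Q_t$ be the law of $\xi$ under $\nu_t$, and set
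\[
\Phi_t=\log\frac{Q_t(\xi)}{\rho(\xi)},\qquad h(t)=\nu_t(\Phi_t).
\]
By \eqref{eq:forward},
\begin{equation}\label{eq:balance}
h'(t)=\sum_{x\in B_{s+4\ell}}\nu_t(\cL_x\Phi_t).
\end{equation}
Since $\omega_V$ determines $z\cap B_{s-2\ell}$, the total weight of the values taken by $\xi$ is at most $(1+e^{-\ell})^{|A|}$. Jensen's inequality then gives the first of the bounds
\begin{equation}\label{eq:hbounds}
-\e_r\le h(t)\le r^C .
\end{equation}

We next treat the case $\nu_0=\mu$, for which a slightly different weight is convenient. In the claims below, the factor $e^{-\ell|A\setminus\zeta|}$ can be replaced by any positive function $m(\zeta\cap A)$ whose logarithm changes by at most $C\ell^{d+1}$ under one flip of $\omega$. For the applications in this paper the second bound of the proposition is needed only when
\begin{equation}\label{eq:ergodic}
\mu\big(0\notin[Y]_{B_\ell}\big)\le\e_\ell,
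\end{equation}
and then the weight above is adequate. Indeed $\{\omega:\xi(\omega)=\xi\}\subset\cE(\xi)$, so $\Phi_0\le\ell|A\setminus z|$ and
\begin{equation}\label{eq:h0}
h(0)\le\e_r .
\end{equation}
By Lemma \ref{lem:local} applied to $Z=B_{2\ell}$, condition \eqref{eq:ergodic} holds whenever $\Z^d$ has no fort. \emph{From now on, the case $\nu_0=\mu$ of Proposition \ref{prop:diss} is asserted, and used, only when $\Z^d$ has no fort.}

We now estimate the terms of \eqref{eq:balance}, dropping $t$ from the notation.

\begin{claim}[Bulk terms]\label{cl:bulk}
If $x\in B_{s-4\ell}$, then $\nu(\cL_x\Phi)\le-\cD_x^V(\nu)$.
\end{claim}
\begin{proof}
Both $k_x(\omega)$ and $\xi^x:=\xi(\omega^x)$ are functions of $\xi=\xi(\omega)$. Given $\omega_V$, the conditions in $\cE(\xi)$ which involve only sites of $V$ hold automatically. The others involve only $\omega_{V\cap A}$ and $z\cap A$, which the flip does not change. So $\rho(\xi)/\mu(\omega_V)$ is invariant under the flip. With $J(\xi)=Q(\xi)k_x$, detailed balance gives $\Phi(\xi^x)-\Phi(\xi)=\log(J(\xi^x)/J(\xi))$ when $c_x=1$. Hence
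\[
\nu(\cL_x\Phi)=-\frac12\sum_{\xi:\,c_x=1}\big(J(\xi)-J(\xi^x)\big)\log\frac{J(\xi)}{J(\xi^x)}\le-2\sum_\xi\Big(\sqrt{J(\xi)}-\sqrt{J(\xi^x)}\Big)^2 .
\]
By subadditivity and \eqref{eq:diss}, the last sum is at least $2\cD^V_x(\nu)$.
\end{proof}

\begin{claim}[Large increments]\label{cl:tail}
For any $x$, let $\Delta(\omega)=\Phi(\omega^x)-\Phi(\omega)$. Then $\nu(e^\Delta)\le e^{C\ell^{d+1}}$.
\end{claim}
\begin{proof}
Write $\xi\sim\tilde\xi$ if $\xi=(\sigma,\zeta)=\xi(\omega)$ and $\tilde\xi=(\tilde\sigma,\tilde\zeta)=\xi(\omega^x)$ for some $\omega$. Each value is related to at most $e^{C\ell^d}$ others.

Take a configuration in $\cE(\xi)$. Give it the values $\tilde\sigma$ on $V$, and in $(U\setminus V)\cap B_{4\ell}(x)$ infect exactly the sites of $\tilde\zeta$. We check that the result is in $\cE(\tilde\xi)$. A small fort of $\tilde\zeta$ inside $B_{4\ell}(x)$ either has a site outside $V$, which is now infected, or lies in $V$, where $\tilde\sigma$ meets it. Any other small fort of $\tilde\zeta$ is at distance more than $3\ell$ from $x$. It is thus a fort of $\zeta$, and none of its sites has been healed.

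The modification involves at most $C\ell^d$ sites, so $\rho(\xi)\le e^{C\ell^{d+1}}\rho(\tilde\xi)$. Finally,
\[
\nu(e^\Delta)\le\sum_{\xi\sim\tilde\xi}\rho(\xi)\,\frac{Q(\tilde\xi)}{\rho(\tilde\xi)}\le e^{C\ell^{d+1}}.\qedhere
\]
\end{proof}

The next claim is the reason for the choice of $\rho$. For the usual relative entropy, the boundary terms are only bounded by the square root of the dissipation.

\begin{claim}[Boundary terms]\label{cl:flux}
If $x\in B_{s+4\ell}\setminus B_{s-4\ell}$, then
\[
\nu(\cL_x\Phi)\le C\ell^{d+3}\sum_{y\in B_{6\ell}(x)}\cD_y^{V'}(\nu)+\e_r .
\]
\end{claim}
\begin{proof}
We work on $\{0,1\}^{V'}$. Write $J(\omega)=\nu(\omega)k_x(\omega)$, $J^x(\omega)=J(\omega^x)$ and $\cD=\cD_x^{V'}(\nu)$. Let $\hat\Delta$ be $\Delta$ truncated to $[-\lambda,\lambda]$, with $\lambda=\ell^{d+2}$. Then $\Delta\le\hat\Delta+e^{\Delta-\lambda}$, and $\hat\Delta$ changes sign under the flip. By Claim \ref{cl:tail} and the Cauchy--Schwarz inequality,
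\begin{equation}\label{eq:CS}
\nu(\cL_x\Phi)\le\frac12\sum(J-J^x)\hat\Delta+\e_r\le\lambda(\cD+S)+\e_r,\qquad S=\sum(J+J^x)(\Delta^2\wedge1).
\end{equation}
Let $B=B_{6\ell}(x)$, $g=\sqrt{f_{V'}}$ and $\chi=\mu((g-E_Bg)^2)$. By \eqref{eq:poincare} and Proposition \ref{prop:gap}, it suffices to prove that $S\le C(\cD+\chi)+\e_r$.

\smallskip\emph{Flips which change $z$.}
Let $N=\{c_x=1,\ z(\omega)\ne z(\omega^x)\}$. If $c_x=1$, then $\omega$ and $\omega^x$ have the same closure $Z$ in $B$, and comparable weights. On $N$, at least one of them has $z\cap B_{2\ell}(x)\subsetneq Z\cap B_{2\ell}(x)$. So $E_B\id_N\le\e_r$ by Lemma \ref{lem:local}. By \eqref{eq:rare}, the contribution of $N$ to $S$ is at most $2\nu(N)\le4\chi+\e_r$. If $x\notin V$ the other legal flips have $\Delta=0$, and we are done.

\smallskip\emph{Flips which preserve $z$.}
Let $x\in V$ and write $\xi=(\omega_x,\xi')$, where $\xi'=(\omega_{V\setminus\{x\}},z\cap U)$. For $i\in\{0,1\}$ define
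\[
\theta(i\mid\xi')=\frac{\rho(i,\xi')}{\rho(0,\xi')+\rho(1,\xi')},\qquad Q^\theta(i,\xi')=Q(\xi')\,\theta(i\mid\xi'),\qquad\psi=\log\frac{Q(\xi)}{Q^\theta(\xi)},
\]
with $\theta=1/2$ if the denominator vanishes. Since $\Phi-\psi$ is a function of $\xi'$, a flip which preserves $z$ has $\Delta=\psi(\omega^x)-\psi(\omega)$. Using $J^x\le2J+2(\sqrt J-\sqrt{J^x})^2$, these flips contribute at most $C\cD+C\nu(\psi^2\wedge1)$ to $S$.

For finite measures let $\Hel(Q_1,Q_2)=\|\sqrt{Q_1}-\sqrt{Q_2}\|_2$. This distance decreases when one takes images, and its square is at most $\|Q_1-Q_2\|_1$. Since $\psi^2\wedge1\le C(1-e^{-\psi/2})^2$, we have $\nu(\psi^2\wedge1)\le C\Hel(Q,Q^\theta)^2$. Let $\bar\nu=(E_Bg)^2\mu$, and let $\bar Q$ be its image under $\xi$. As $\Hel(\nu,\bar\nu)^2=\chi$,
\[
\Hel(Q,Q^\theta)\le2\sqrt\chi+\|\bar Q-\bar Q^\theta\|_1^{1/2}.
\]
It remains to prove that $\|\bar Q-\bar Q^\theta\|_1\le\e_r$.

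\smallskip\emph{The weight matches every local equilibrium.}
The measure $\bar\nu$ is a mixture, of total mass at most one, of laws under which $\omega_{B^c}$ is fixed and $Y\cap B$ has law $\pi_Z$. By linearity we may consider one such law. Let $z^*$ be equal to $Z$ in $B_{3\ell}(x)$ and to $z$ elsewhere. By Lemma \ref{lem:local}, $z=z^*$ except with probability $\e_r$. Put
\[
H=\{x\}\cup(B_\ell(x)\setminus V),\qquad\xi^*=(\omega_{V\setminus\{x\}},z^*\cap U).
\]
Then $\xi^*$ is a function of $\omega_{H^c}$. It is therefore enough to show that
\begin{equation}\label{eq:match}
\pi_Z\Big(\big|\pi_Z(\omega_x=0\mid\omega_{H^c})-\theta(0\mid\xi^*)\big|\Big)\le\e_r .
\end{equation}
We may discard the values of $\omega_{H^c}$ for which the denominator in $\theta$ vanishes, since they force $z\ne z^*$. For the other values, $\theta(0\mid\xi^*)$ is the probability that $x$ belongs to a $q$-random subset of $z^*\cap U$, conditioned to agree with $\omega$ on $V\setminus\{x\}$ and to meet all small forts. If $x\notin Z$ both terms in \eqref{eq:match} vanish.

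If $x\in Z$, apply Lemma \ref{lem:exchange} with $D=\{x\}$ to this law and to $\pi_Z(\cdot\mid\omega_{H^c})$. By (F3), the difference in \eqref{eq:match} is at most the probability that $(Y\cap B_\ell(x)\setminus H)\cup W$ fails to isolate $x$ in $Z$, where $W$ is a $q^2$-random subset of $Z\cap H$. When $Y$ has law $\pi_Z$, this union dominates a $q^2$-random subset of $Z\cap B_\ell(x)$. Brittleness now gives \eqref{eq:match}.
\end{proof}

We can now conclude. Let $s_k=r+10\ell+20\ell k$ for $0\le k\le n:=\lfloor r/(30\ell)\rfloor$, so that $s_n\le2r$, and let
\[
I_k=\int_0^t\sum_{x\in B_{s_k-10\ell}}\cD_x^{B_{s_k}}(\nu_{t'})\,dt'.
\]
Take $s=s_k$ with $k<n$. The sites $y$ in Claim \ref{cl:flux} lie in $B_{s_{k+1}-10\ell}\setminus B_{s_k-10\ell}$, and each occurs at most $C\ell^d$ times. Since dissipation is monotone in the volume, the integral of the sum of $\cD_y^{V'}$ over this shell is at most $I_{k+1}-I_k$. Integrating \eqref{eq:balance}, we obtain
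\[
I_k\le h_*+M(I_{k+1}-I_k),\qquad M=C\ell^{2d+3}.
\]
Here $h_*=r^C+\e_rt$ by \eqref{eq:hbounds}, and $h_*=\e_r(1+t)$ when \eqref{eq:h0} holds. Hence $I_0\le h_*+(1+1/M)^{-n}I_n$. Choose $c_1$ so small that $n\ge M\sqrt r$. Since $I_n\le Cr^dt$, the last term is $\e_rt$, and the proof is complete.\qed

\subsection{Almost superharmonic functions and proof of Theorem \ref{thm:general}}
We first convert Proposition \ref{prop:diss} into a pointwise statement.

\begin{lemma}[Lyapunov function for a rare event]\label{lem:potential}
Let $a:\Omega\to[0,1]$ depend on $B_r$ and satisfy $E_{B_r}a\le\e_r$. There is a function $v$ depending on $B_{3r}$ such that
\[
0\le v\le r^C,\qquad \cL v\le-a+\e_r .
\]
If $\Z^d$ has no fort, then in addition $\mu(v)\le\e_r$.
\end{lemma}
\begin{proof}
Consider the Markov chains on $\{0,1\}^{B_{3r}}$ in which the sites of $B_{2r}$ flip with the KCM rates, and every other site flips with a rate in $\{0,1\}$ which is an arbitrary function of the configuration. They all satisfy \eqref{eq:forward}. By \eqref{eq:poincare}, \eqref{eq:rare} and the two propositions, there is $0<\eta\le\e_r$ such that, for all these chains and all initial laws,
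\[
\int_0^t\nu_{t'}(a)\,dt'\le r^C+\eta t .
\]
If $\nu_0=\mu$ and $\Z^d$ has no fort, the right-hand side can be replaced by $\eta(1+t)$.

Let $\gamma=\sqrt\eta$. Among the finitely many generators $\cL'$ of these chains, choose one which maximises $\sum_\omega v(\omega)$, where $v=(\gamma-\cL')^{-1}a$. Integrating the bounds above against $\gamma e^{-\gamma t}dt$ gives $v\le r^C+\gamma$ and, in the second case, $\mu(v)\le\eta+\gamma$.

Let $\cL''$ give rate one to precisely those flips outside $B_{2r}$ which increase $v$. Then $\cL''v\ge\cL'v$, so $(\gamma-\cL'')v\le a$. If this inequality were strict somewhere, $(\gamma-\cL'')^{-1}a$ would have a larger sum than $v$. So it is an equality. Since the KCM rates lie in $[0,1]$, we get $\cL v\le\cL''v=-a+\gamma v$.
\end{proof}

\begin{lemma}[Improving the drift]\label{lem:step}
Let $u:\Omega\to[0,1]$ depend on $B_r$, with $\cL u\le\eta$ for some $\eta\in[0,1]$. Let $B=B_{\kappa r}$ and $w=P^B_ru$. There is $v$ depending on $B_{3\kappa r}$ such that
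\[
0\le v\le r^C,\qquad\cL v\le\e_r,\qquad\cL(w+\eta v)\le\e_r ,
\]
with constants independent of $u$ and $\eta$.
\end{lemma}
\begin{proof}
We have $\cL^Bw=P_r^B\cL^Bu\le\eta$. Moreover $\cL^Bu$ has mean zero on every class, so Proposition \ref{prop:gap} gives
\[
E_B\big((\cL^Bw)^2\big)\le\gamma^4,\qquad\gamma^4:=|B_r|^2e^{-2r/T(\kappa r)}\le\e_r .
\]
Let $a$ be the indicator of $\{\cL^Bw>\gamma\}$. Then $E_Ba\le\gamma^2$ and, by \eqref{eq:speed}, $\cL w\le\eta a+\e_r$. Take for $v$ the function associated with $a$ by Lemma \ref{lem:potential} at scale $\kappa r$.
\end{proof}

A bound $\cL u\le\e_r$ normally controls $P_tu$ only for $t\ll1/\e_r$. Here it does so for all times.

\begin{proposition}[Infinite horizon]\label{prop:forever}
Let $u:\Omega\to[0,1]$ depend on $B_r$, with $\cL u\le\e_r$.
\begin{enumerate}[(a)]
\item $P_tu\le u+\e_r$ for all $t\ge0$.
\item For every $R\ge r$ there is $u_R:\Omega\to[0,1]$ depending on $B_R$ such that
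\[
\cL u_R\le\e_R,\qquad\min\big\{u(Y'):[Y']_{B_R}=[Y]_{B_R}\big\}\le u_R(Y)\le u(Y)+\e_r .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $r_k=(3\kappa)^kr$ and $u^{(0)}=u$. Let $\eta_0$ be the assumed bound on $\cL u$, and let $\eta_{k+1}$ be the bound $\e_{r_k}$ of Lemma \ref{lem:step}. Using the functions $v_k$ given by that lemma, define inductively
\[
u^{(k+1)}=1\wedge\big(P_{r_k}^{B_{\kappa r_k}}u^{(k)}+\eta_kv_k\big).
\]
Truncation at $1$ preserves a non-negative upper bound on the drift. So $u^{(k)}$ depends on $B_{r_k}$ and $\cL u^{(k)}\le\eta_k$. Moreover $u^{(k+1)}\le u^{(k)}+\eta_k(r_k+r_k^C)$, and summing gives $u^{(k)}\le u+\e_r$ for all $k$.

For (b), take $u_R=u^{(k)}$ with $r_k\le R<r_{k+1}$. The lower bound holds because all the dynamics used to build $u^{(k)}$ preserve $[Y]_{B_R}$.

For (a), write $t=r_0+\dots+r_{k-1}+t'$ with $0\le t'<r_k$. By \eqref{eq:speed}, $P_{r_j}u^{(j)}\le u^{(j+1)}+\e_{r_j}$. Therefore
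\[
P_tu\le P_{t'}u^{(k)}+\e_r\le u^{(k)}+\eta_kr_k+\e_r\le u+\e_r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
(a) Let $Z_n$ be admissible sets converging pointwise to the closed set $Z$. By Lemma \ref{lem:exchange}, (F3) and brittleness, the marginals of $\pi_{Z_n}$ on any finite set converge, to a limit which does not depend on the sequence. Detailed balance passes to the limit; sites outside $Z$ never flip, as $Z$ is closed. By Lemma \ref{lem:local}, every $x\in Z$ belongs to $[Y]$ almost surely.

(b) Apply Proposition \ref{prop:diss} to the constant family $\nu_t=\nu$, and let $t\to\infty$ and then $r\to\infty$. By monotonicity in the volume, $\cD_x^V(\nu)=0$ for all $x$ and $V$. By \eqref{eq:poincare}, $\nu$ is then invariant under every $E_{B_n}$. So for local $f$ and large $n$ we have $\nu(f)=\int\pi_{[Y]_{B_n}}(f)\,\nu(dY)$. Since $[Y]_{B_n}\uparrow[Y]$, the proof of (a) gives the result.

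(c) For a bounded function $u$ let $\osc(u)=\limsup_t\nu P_tu-\liminf_t\nu P_tu$. This is a seminorm. Under the hypotheses of Proposition \ref{prop:forever} we have $\nu P_{s+t}u\le\nu P_su+\e_r$ for all $s,t$, hence $\osc(u)\le\e_r$.

Let $f$ be local. After an affine change, $0\le f\le1$ and $\cL f\le1$. Apply Lemma \ref{lem:step} to $f$, with $\eta=1$ and $r$ large. After division by a power of $r$, both $v$ and $w+v$ satisfy the hypotheses of Proposition \ref{prop:forever} at scale $3\kappa r$. Hence $\osc(w)\le\e_r$, and \eqref{eq:speed} gives $\osc(f)=\osc(P_rf)\le\e_r$. Letting $r\to\infty$, we see that $\nu P_tf$ converges. The limit law is stationary by the Feller property.
\end{proof}

\section{The Duarte KCM and the other nearest-neighbour KCM}\label{sec:duarte}

Let $d=2$, and denote by $\mathsf N,\mathsf S,\mathsf E,\mathsf W$ the four neighbours of the origin. A family is \emph{nearest-neighbour} if all its rules are subsets of $\{\mathsf N,\mathsf S,\mathsf E,\mathsf W\}$. The Duarte family consists of the three pairs in $\{\mathsf N,\mathsf S,\mathsf W\}$. Following \cite{BSU}, a direction $u\in S^1$ is \emph{stable} if no rule lies in $\{x:\langle x,u\rangle<0\}$, and $\cU$ is \emph{subcritical} if every semicircle contains infinitely many stable directions. The measure $\mu$ is ergodic for the KCM at every $q$ exactly when $\cU$ is not subcritical \cite{BSU,BBPS,CMRT}.

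Let $\cM_\beta$ be the set of laws under which $Y$ stochastically dominates a $\beta$-random set. It contains the product measures of density $q_0\in[\beta,1]$.

\begin{theorem}\label{thm:quench}
Let $\cU$ be the Duarte family, or any other nearest-neighbour family on $\Z^2$ which is not subcritical. For all $q,\beta\in(0,1)$ there are $c,C>0$ such that
\[
|\nu P_tf-\mu(f)|\le C\|f\|_\infty\,e^{-t^c}
\]
for all $\nu\in\cM_\beta$, all $t\ge0$ and all $f$ depending on $B_t$.
\end{theorem}

For a nearest-neighbour family, stability is constant on each open quadrant of $S^1$. So $\cU$ is not subcritical iff two adjacent open quadrants are unstable. After a rotation, this means that
\begin{equation}\label{eq:rules}
\text{each of the pairs }\{\mathsf W,\mathsf N\}\text{ and }\{\mathsf W,\mathsf S\}\text{ contains a rule.}
\end{equation}
We assume \eqref{eq:rules} and $\beta\le q$ from now on. The plane $\Z^2$ then has no fort: consider the top site of the leftmost column of a finite set. We need two propositions.

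\begin{proposition}\label{prop:brittle}
The family $\cU$ is brittle at every density $\delta\in(0,1)$.
\end{proposition}

\begin{proposition}\label{prop:cert}
For every $R$ there is $u:\Omega\to[0,1]$ depending on $B_R$ such that $u=1$ whenever $0\notin[Y]_{B_R}$, and
\[
\cL u\le\e_R,\qquad\sup_{\nu\in\cM_\beta}\nu(u)\le\e_R .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:quench}]
We may take $t$ large. By finite speed of propagation, we can replace $\Z^2$ by the torus obtained from $B_{\kappa\lceil t\rceil}$, at a cost $\e_t\|f\|_\infty$. Let $\nu_s=g_s^2\mu$ be the law at time $s$ on the torus, and let $R=\lfloor t^{1/6}\rfloor$. Proposition \ref{prop:cert} is a local statement, so for every site $y$ and $s\le t$,
\[
\nu_s\big(y\notin[Y]_{B_R(y)}\big)\le\e_R(1+t)\le\e_t .
\]

Let $B=B_{3R}(x)$ and $\Gamma_x=\{x\in[Y\setminus\{x\}]_B\}$. By \eqref{eq:rules}, an infected square frame infects its interior. So $\Gamma_x$ holds if $y\in[Y]_{B_R(y)}$ for all $y$ with $\|y-x\|_\infty=R+1$, and thus $\nu_s(\Gamma_x^c)\le\e_t$. The event $\Gamma_x$ does not depend on $\omega_x$, and on it $E_Bg_s$ does not depend on $\omega_x$ either. Hence
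\[
\mu(\var_xg_s)\le\mu\big((g_s-E_Bg_s)^2\big)+\nu_s(\Gamma_x^c).
\]

Let $h(s)=\mu(g_s^2\log g_s^2)$. As in Claim \ref{cl:bulk}, $h'(s)\le-\sum_x\mu(c_x\var_xg_s)$ for $s>0$. The logarithmic Sobolev inequality for the product measure \cite{DS} states that $h(s)\le C\sum_x\mu(\var_xg_s)$, with $C$ depending only on $q$. Together with \eqref{eq:poincare} and Proposition \ref{prop:gap}, this yields
\[
h(s)\le-CR^3h'(s)+\e_t,\qquad 0<s\le t.
\]
Since $h(0)\le Ct^2$ and $R^3\le\sqrt t$, we get $h(t)\le\e_t$. Pinsker's inequality concludes the proof.
\end{proof}

\subsection{Geometry of closed sets and proof of Proposition \ref{prop:brittle}}
By \eqref{eq:rules}, an infected vertical interval $K$ infects $K+e_1$ as soon as there is an infected site in $K+e_1$, or immediately above or below it. The next lemma is the usual growth mechanism of the Duarte model \cite{Mou,BDMS}, at fixed density.

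\begin{lemma}[Growth in a rectangle]\label{lem:rect}
There are $c_0,C_0>0$, depending only on $\delta$, with the following property. Let $W$ be a $\delta$-random subset of a rectangle $D$ of height $a$ and width $b$.
\begin{enumerate}[(a)]
\item Any given row of $D$ lies in $[W]_D$ with probability at least $2c_0-b(1-\delta)^a$.
\item If $b\ge C_0a$, some column of $D$ lies in $[W]_D$ with probability at least $c_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Require the leftmost site of the given row to be in $W$. Then move to the right, carrying an infected interval $K$ which initially consists of this site. While $|K|<a$, select a site of $D$ immediately above or below $K+e_1$. If it is in $W$, the interval advances and gains this site. If not, but $K+e_1$ meets $W$, the interval advances. Otherwise we declare failure.

At size $k$, a step is a gain with probability $\delta$ and a failure with probability $(1-\delta)^{k+1}$. So the interval reaches size $a$, or the last column, with probability at least
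\[
2c_0:=\delta\prod_{k\ge1}\frac{\delta}{\delta+(1-\delta)^{k+1}}>0 .
\]
Once it has size $a$, it advances as long as each column meets $W$. This proves (a). The expected number of steps before failure or size $a$ is at most $a/\delta$, and (b) follows from Markov's inequality.
\end{proof}

Let $Z$ be admissible. We call its maximal vertical intervals \emph{bars}, and we compare bars through their sets of heights. Suppose that a bar $J'$ shares a height with a bar $J$ in the next column to the right. Then $J'\subset J$, by \eqref{eq:rules} and because $Z$ is closed in a box. We call $J$ the \emph{parent} of $J'$. Each bar has at most one parent, so horizontal adjacency makes the bars into a forest.

\begin{proof}[Proof of Proposition \ref{prop:brittle}]
Take $x=0$ and $n=\lfloor\ell^{1/6}\rfloor$. If $W$ does not isolate $0$, there is a nearest-neighbour path $\gamma$ in $(Z\cap B_\ell)\setminus\overline W$ from $0$ to the complement of $B_{\ell/2}$. Let $J$ and $J'$ be bars visited by $\gamma$ in its rightmost and leftmost columns respectively. All bars visited by $\gamma$ are descendants of $J$, where $J$ counts as its own descendant. There are at most $|B_\ell|^2$ choices for $(J,J')$, so by a union bound we may fix them.

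\smallskip\emph{Horizontal barriers.}
Let $Z_J$ be the union of the descendants of $J$, intersected with $B_\ell$. Each row of $Z_J$ is either empty or a segment ending in the column of $J$. Split the heights $1,\dots,n^2$ into $n$ bands of $n$ consecutive heights. In each band select a shortest row of $Z_J$.

If this row is not empty, the rectangle formed by its columns and by the heights of the band lies in $Z_J$. By Lemma \ref{lem:rect}(a), the row is infected inside this rectangle with probability at least $c_0$, independently for different bands. So, except with probability $(1-c_0)^n$, some row of $Z_J$ at a height in $[1,n^2]$ is empty or contained in $\overline W$. The same holds for negative heights. On these events $\gamma$ stays at heights in $I=[-n^2,n^2]$, and therefore it visits more than $\ell/2$ columns.

\smallskip\emph{Vertical barriers.}
Since the bars form a forest, $\gamma$ visits every bar on the chain from $J'$ to $J$. The traces of these bars on $I$ are non-empty nested intervals, so they take at most $3n^2$ values. Hence the trace is constant over at least $\ell/(6n^2)$ consecutive columns. This gives a rectangle in $Z\cap B_\ell$ of height $a\le3n^2$, determined by $(J,J')$, each of whose columns is visited by $\gamma$.

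For large $\ell$ this rectangle contains $n$ disjoint rectangles of height $a$ and width at least $C_0a$. By Lemma \ref{lem:rect}(b), one of its columns lies in $\overline W$ except with probability $(1-c_0)^n$. As $\gamma$ avoids $\overline W$, the probability that $0$ is not isolated is at most $3|B_\ell|^2(1-c_0)^n$.
\end{proof}

\subsection{Survival of droplets and proof of Proposition \ref{prop:cert}}

\begin{definition}[Certificates]
Let $\cP$ be an increasing property of subsets of $\Z^2$, and let $B$ be a square of radius $R$. A \emph{certificate for $\cP$ in $B$} is a function $u:\Omega\to[0,1]$ depending on $B$, such that $\cL u\le\e_R$ and $u=1$ whenever $[Y]_B$ fails $\cP$. Its \emph{cost} is $\|u\|_\beta=\sup_{\nu\in\cM_\beta}\nu(u)$.
\end{definition}

We have to build a certificate for ``contains $0$'' of cost $\e_R$. The cost of $u$ is the expectation of $\max_{Y\supset W}u(Y)$ for a $\beta$-random set $W$. It is thus subadditive, and multiplicative for functions depending on disjoint sets.

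We use three operations on certificates. They will be nested a bounded number of times, so the constants hidden in $\e_R$ remain uniform.

\smallskip\emph{Extension.} By Proposition \ref{prop:forever}(b), a certificate $u$ in $B_r(x)$ yields a certificate $u_R\le u+\e_r$ in $B_R(x)$, for the same property and for every $R\ge r$.

\smallskip\emph{Combination.} Take at most $R^C$ certificates $u_i$ for properties $\cP_i$, in squares of radius at least $R^c$ contained in $B_R$. Then $1\wedge\sum_iu_i$ is a certificate in $B_R$ for ``all $\cP_i$ hold''. If the squares are disjoint, $\prod_iu_i$ is a certificate for ``some $\cP_i$ holds'', because $\cL\prod_iu_i=\sum_i(\cL u_i)\prod_{j\ne i}u_j$.

\smallskip The third operation creates a patch of equilibrium.

\begin{lemma}[Warming up]\label{lem:warm}
For every $K$ there is $\alpha=\alpha(K,\beta)>0$ with the following property. Let $u$ be a certificate in $B_R$, $R\ge K$. Suppose that $\nu'(u)\le1/2$ for all $\nu'\in\cM_{\beta/3}$ whose marginal on $B_K$ is $\mu$. Then there is a certificate for the same property in $B_{\kappa R}$, of cost at most $1-\alpha$.
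\end{lemma}
\begin{proof}
Let $B=B_{\kappa R}$. The function $P_1^Bu$ is a certificate in $B$, by \eqref{eq:speed} and because the dynamics preserves $[Y]_B$. Given $\nu\in\cM_\beta$, couple the initial state with a $\beta$-random set $W\subset Y$. Consider the following event:
\begin{itemize}
\item $W\supset B_{K+1}$, and no clock of $B_{K+1}\setminus B_K$ rings before time $1$;
\item each clock of $B_K$ rings exactly once before time $1$, column by column from right to left, and upwards in each column.
\end{itemize}
Its probability $2\alpha>0$ depends only on $K$ and $\beta$. On this event all these rings are legal, by \eqref{eq:rules}. So, conditionally on it, the state of $B_K$ at time $1$ consists of independent coins, and the surrounding frame is infected. Outside $B_{K+1}$, the sites of $W$ whose clock has not rung are still infected. The conditional law at time $1$ is therefore one of the laws $\nu'$ in the statement. Hence $\nu(P_1^Bu)\le1-\alpha$.
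\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cert}]
A \emph{segment} is a horizontal or vertical interval.

\smallskip\emph{Step 1: a patch of equilibrium survives.}
Let $w$ be the indicator of $\{B_K\not\subset[Y]_{B_{2K}}\}$. Since $\Z^2$ has no fort, \eqref{eq:ergodic} gives $\mu(w)\le\e_K$. Let $a$ be the indicator that some legal flip changes $w$, so that $\cL w\le|B_{2K}|a$.

Let $Z$ be closed in $B_{3K}$. By Lemma \ref{lem:local}, $w$ equals the constant $\id_{\{B_K\not\subset Z\}}$ except with $\pi_Z$-probability $\e_K$. A legal flip in $B_{2K}$ stays in $\Omega_Z$ and changes the weight by a bounded factor. Hence $E_{B_{3K}}a\le\e_K$. With $v$ given by Lemma \ref{lem:potential},
\[
u_K=1\wedge\big(w+|B_{2K}|v\big)
\]
is a certificate for ``contains $B_K$'' in $B_{9K}$, and $\mu(u_K)\le\e_K$. Its extensions $u_{K,R}$, for $R\ge9K$, satisfy
\begin{equation}\label{eq:patch}
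\nu'(u_{K,R})\le\e_K\qquad\text{for every law $\nu'$ with marginal $\mu$ on }B_{9K}.
\end{equation}

\smallskip\emph{Step 2: long segments are met.}
Fix $K$ such that the bound in \eqref{eq:patch} is at most $1/2$. For all $R\ge9K$, Lemma \ref{lem:warm} gives a certificate for ``contains $0$'' in $B_{\kappa R}$, of cost at most $1-\alpha$ with $\alpha$ independent of $R$.

Let $I$ be a segment of $m$ sites, and take $R=\lfloor\sqrt m\rfloor$. Multiply at least $c\sqrt m$ translates of this certificate, in disjoint squares centred on $I$, and then extend the product. For each $R\ge2m$ we obtain a certificate $u_{I,R}$ for ``meets $I$'', in the square of radius $R$ around an endpoint of $I$. Since $\beta$ is arbitrary, we can perform this construction with $\beta/3$, and then
\begin{equation}\label{eq:segment}
\|u_{I,R}\|_{\beta/3}\le\e_m .
\end{equation}

\smallskip\emph{Step 3: a patch grows into a large droplet.}
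Let $Z$ be closed in a square containing $B_{m^3}$, and suppose that $Z$ meets every segment of $m$ sites in $B_{m^3}$. Suppose also that $Z\supset B_m(se_1)$ with $0\le s\le m^2$. By \eqref{eq:rules}, $Z$ contains $[s-m,m^3]\times[-m,m]$. Each of the rows $\pm(m+1)$ has a site of $Z$ with abscissa in $[s-m,s-1]$, from which infection runs to the right. So $Z$ contains $[s,m^3]\times[-m-1,m+1]$. In particular it contains $B_{m+1}(s'e_1)$, with $s'=s+m+1\le(m+1)^2$.

Now let $K$ be a new large constant, and let $n\ge K$. By induction on $m$,
\[
w_n=1\wedge\Big(u_{K,n^3}+\sum_{m=K}^n\ \sum_{I\subset B_{m^3},\,|I|=m}u_{I,n^3}\Big)
\]
is a certificate in $B_{2n^3}$ for ``contains $B_n(se_1)$ for some $0\le s\le n^2$''. If $\nu'\in\cM_{\beta/3}$ has marginal $\mu$ on $B_{9K}$, then \eqref{eq:patch} and \eqref{eq:segment} give
\[
\nu'(w_n)\le\e_K+\sum_{m\ge K}Cm^6\e_m\le\frac12
\]
for $K$ large enough. Fix such a $K$. By Lemma \ref{lem:warm}, the same property has a certificate $\tilde w_n$ in $B_{2\kappa n^3}$ of cost at most $1-\alpha'$, where $\alpha'>0$ does not depend on $n$.

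\smallskip\emph{Step 4: some droplet reaches the origin.}
Multiply the translates of $\tilde w_n$ by $-5\kappa n^3je_1$, for $j=1,\dots,n$. Their squares are disjoint and lie in $B_{7\kappa n^4}$. Add the certificates $u_{I,2n}$ for all vertical segments $I\subset B_{7\kappa n^4}$ of $n$ sites, and truncate at $1$. The resulting function $u$ depends on $B_{8\kappa n^4}$ and satisfies
\[
\cL u\le\e_n,\qquad\|u\|_\beta\le(1-\alpha')^n+\e_n .
\]
Suppose that $u(Y)<1$. Then $[Y]_{B_{8\kappa n^4}}$ contains a square of radius $n$ centred on the negative horizontal axis, and it meets all these segments. By \eqref{eq:rules} the square advances to the right, one column at a time, and infects the origin. Given $R$, it remains to choose the largest $n$ with $8\kappa n^4\le R$.
\end{proof}

\end{document}
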